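\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\load}{\mathrm{load}}

\title{A Shortcut to the Center of the Point Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Har-Peled and Jones \cite{HJ} compute (roughly) a $1/d^2$-centerpoint of a point set in $\R^d$ in $\tO(d^7)$ time. We compute a $\frac{1-\gamma}{2(d+1)}$-centerpoint, for any constant $\gamma>0$, in $\tO(d^\omega)$ time, where $\omega$ is the exponent of matrix multiplication. Up to logarithms, this is the cost of a single Radon point. The algorithm solves one random linear system and returns a weighted average of $\tO(d)$ sample points.

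We then remove the factor of two. A $\frac{1-\gamma}{d+1}$-centerpoint can be computed in $\tO(d^{6.38})$ time, and an exact centerpoint of $n$ points in $(nd)^{O(1)}$ expected time. These bounds count operations on a real RAM, and do not depend on the coordinates of the input. We also obtain quality $\frac1{2(d+1)}$ in deterministic polynomial time.
\end{abstract}

\section{Introduction}

\paragraph*{Notation.}
Throughout, $D=d+1$. The constants in $O(\cdot)$ are absolute. The notation $\tO(\cdot)$ hides fixed powers of $\log(d/(\gamma\varphi))$, where $\gamma$ is the accuracy and $\varphi$ is the failure probability. We fix $\omega>2$ such that $N\times N$ matrices can be multiplied with $O(N^\omega)$ operations; both $\omega=3$ and $\omega=2.38$ qualify. Time is measured on a real RAM with square roots, which can draw random indices and Gaussian variables at unit cost. Points may repeat, and general position is not assumed.

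\paragraph*{Computing centerpoints.}
The \emph{depth} of a point $c$, with respect to a set $P$ of $n$ points in $\R^d$, is the least number of points of $P$ in a closed halfspace containing $c$. A point of depth at least $\alpha n$ is an \emph{$\alpha$-centerpoint}, and $\alpha$ is its \emph{quality}. Quality $1/(d+1)$ is always attainable, and in general no more.

Clarkson \emph{et al.} \cite{CEMST} reached quality $\Omega(1/d^2)$ in $\tO(d^9)$ time by iterating Radon points. Har-Peled and Jones \cite{HJ} improved this to quality $(1-\gamma)/(d+2)^2$ in $\tO(\gamma^{-4}d^7)$ time, or $\tO(\gamma^{-4}d^{\omega+4})$ with fast matrix multiplication. Recently, da Fonseca and Dutta \cite{FD} obtained quality roughly $1/(4d^2)$ in $\tO(d^{\omega+3})$ time. The known deterministic algorithms \cite{MS,MW} take quasi-polynomial time.

\paragraph*{Beyond quality $1/d^2$.}
In the polynomial time algorithms of better quality, the running time depends on the numbers in the input. Cherapanamjeri \cite{Ch} achieved quality $\Omega(1/d)$ up to an additive geometric error, in time polynomial in the inverse of that error. Dutta and Pisula \cite{DP} achieved quality $\Omega(1/(d\log d\log\log d))$ by solving $\tO(d^3)$ linear programs exactly, and \cite{FD} reduced their number to $\tO(d^2)$.

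Very recently, Hajiaghayi \cite{Ha} gave a randomized polynomial time algorithm for Tverberg partitions of rational points, and hence for exact centerpoints. Its stated bound is $\tO(N^{1901}(L+1)^{150})$ bit operations, where $L$ is the length of the input and $N$ is the dimension of an auxiliary instance. To our knowledge, no algorithm of quality better than $O(1/d^2)$ was known to use polynomially many operations regardless of the coordinates.

\paragraph*{Our results.}
\begin{enumerate}[label=(\Alph*)]
\item \textbf{Half the optimal quality, in matrix multiplication time.}
We compute a $\frac{1-\gamma}{2(d+1)}$-centerpoint in $\tO((d/\gamma^2)^\omega)$ time, reading only $\tO(d/\gamma^2)$ random input points. See Theorem~\ref{thm:fast}.

\item \textbf{Optimal quality.}
We compute a $\frac{1-\gamma}{d+1}$-centerpoint in $\tO(d^{6.38}\gamma^{-O(1)})$ time, and a $\frac1{d+1}$-centerpoint, with a certificate, in $(nd)^{O(1)}$ expected time. See Theorems~\ref{thm:opt} and~\ref{thm:exact}.

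\item \textbf{A deterministic algorithm.}
A $\frac1{2(d+1)}$-centerpoint can be computed deterministically in $(nd)^{O(1)}$ time. See Corollary~\ref{cor:det}.

\item \textbf{Balancing vectors.}
The main tool rescales $n$ vectors in $\R^D$ so that all their leverage scores are at most $(1+\eps)D/n$. This is a one-sided form of radial isotropic position \cite{Ba,Fo}. Earlier algorithms for that position are iterative, and take either a large polynomial time \cite{DTK,DR} or a time that depends on the conditioning \cite{JLT}. We solve one linear system of size $O(D\eps^{-2}\log n)$. See Theorem~\ref{thm:scale}.
\end{enumerate}
We do not compute Tverberg partitions, and we do not bound the bit length of intermediate numbers, so (B) does not subsume \cite{Ha}. We also leave open whether the optimal quality is attainable in deterministic polynomial time, or in $\tO(d^\omega)$ randomized time.

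\paragraph*{Paper organization.}
Section~\ref{sec:back} lists the tools we use. Section~\ref{sec:fast} proves (A), (C) and (D), and Section~\ref{sec:opt} proves (B). Section~\ref{sec:app} gives an application. Three technical proofs are in Appendix~\ref{app}.

\section{Background}\label{sec:back}

\subsection{Centerpoints and samples}

The \emph{lift} of $p\in\R^d$ is $q=(p,1)\in\R^D$. A closed halfspace is then described by an inequality $\ip wq\ge0$. A nonnegative combination $x$ of lifts, with some positive coefficient, is a positive multiple of the lift of a unique point. We call it the point \emph{represented} by $x$.

For a distribution $\Dist$ on $\R^d$, an $\alpha$-centerpoint is a point such that every closed halfspace containing it has probability at least $\alpha$. A point set is identified with the uniform distribution on it.

\begin{theorem}[$\eps$-sample theorem, see \cite{LLS}]\label{thm:sample}
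Draw $n\ge c\,\eps^{-2}(D+\log\varphi^{-1})$ independent points from $\Dist$, where $c$ is an absolute constant. With probability at least $1-\varphi$, the fraction of these points in every halfspace is within $\eps$ of its probability.
\end{theorem}

\subsection{Linear algebra, linear programs and log-concavity}

We write $|\cdot|$ for the Euclidean (or Frobenius) norm. Row reduction, and hence ranks, kernels and linear systems, take $O(N^\omega)$ time for matrices with at most $N$ rows and columns \cite{IMH}. So does finding an orthonormal basis of a subspace.

The following is the solver of Cohen, Lee and Song \cite{CLS}, as derandomized by van den Brand \cite{vdB}, with the box constraints encoded by slack variables.

\begin{theorem}\label{thm:lp}
Let $A\in\R^{m\times N}$ have orthonormal rows. Let $B\subseteq[-R,R]^N$ be a box, let $|b|,|c|\le R$, and suppose that $\mathrm{opt}=\min\{\ip cx : x\in B,\ Ax=b\}$ exists. For $R\ge2$ and $\eta\in(0,1)$, one can compute $x\in B$ with $|Ax-b|\le\eta$ and $\ip cx\le\mathrm{opt}+\eta$, in $O(N^{2.38}\log(R/\eta))$ time.
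\end{theorem}

\begin{theorem}[Pr\'ekopa \cite{Pr}]\label{thm:prekopa}
If $V(y,s)$ is jointly convex, then $\log\int e^{-V(y,s)}\,dy$ is concave in $s$.
\end{theorem}

\section{Approximating the centerpoint via one linear system}\label{sec:fast}

\subsection{Balanced weights}

\begin{definition}
Let $q_1,\dots,q_n\in\R^D$ be nonzero. Weights $\lambda_1,\dots,\lambda_n\ge0$, not all zero, are \emph{$\sigma$-balanced} if
\[
\lambda_i^2\ip w{q_i}^2\le\sigma\sum_{l=1}^n\lambda_l^2\ip w{q_l}^2
\qquad\text{for all $i$ and all } w\in\R^D.
\]
The least $\sigma$ that works for a given $i$ is the \emph{leverage score} of $i$. The leverage scores add up to the rank of the vectors $\lambda_iq_i$.
\end{definition}

Cherapanamjeri \cite{Ch} used radial isotropy to test a candidate centerpoint, inside a descent over candidates. If one balances the \emph{lifts}, then no search is needed.

\begin{lemma}\label{lem:depth}
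Let $\lambda$ be $\sigma$-balanced weights for the lifts $q_1,\dots,q_n$ of $P$. Then the point represented by $\sum_i\lambda_iq_i$ has depth at least $1/(2\sigma)$.
\end{lemma}
\begin{proof}
Let $w$ describe a closed halfspace containing the point, and let $X_i=\lambda_i\ip w{q_i}$. Then $\sum_iX_i\ge0$. If all the $X_i$ vanish, then the halfspace contains every point of positive weight. There are at least $1/\sigma$ of these, since their leverage scores add up to at least one. Otherwise, let $M=\max_i|X_i|>0$, and let $h$ be the number of positive $X_i$. Then
\[
M^2\le\sigma\sum_iX_i^2\le\sigma M\sum_i|X_i|\le2\sigma M\sum_{i:X_i>0}X_i\le2\sigma M^2h. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:det}
A $\frac1{2(d+1)}$-centerpoint of $n$ points in $\R^d$ can be computed deterministically in $(nd)^{O(1)}$ time.
\end{corollary}
\begin{proof}
Consider $n'$ vectors of rank $D'$. The deterministic algorithm of Dadush and Ramachandran \cite{DR} uses $(n'\log\eta^{-1})^{O(1)}$ operations, and returns one of two things: weights whose leverage scores are all within $\eta$ of $D'/n'$, or a subset $T$ of rank less than $|T|D'/n'$.

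Run it on the lifts with $\eta=1/n^2$, and recurse on $T$ in the second case. Each recursion decreases both the rank and the ratio $D'/n'$. Giving weight zero to the discarded points, we end with $(1+1/n)D/n$-balanced weights. By Lemma~\ref{lem:depth}, the resulting depth exceeds $(n-1)/(2D)$. Being an integer, it is at least $n/(2D)$.
\end{proof}

\subsection{Computing balanced weights}

\subsubsection{Setup}

Fix nonzero vectors $q_1,\dots,q_n\in\R^D$, an integer $r\ge2$, and a noise level $\theta>0$. Let $N=rD$, and identify $\C^N$ with the complex $r\times D$ matrices. A \emph{random form} is generated as follows. Pick a uniform index $i$, and pick $u\in\C^r$ and $G\in\C^{r\times D}$ with independent standard complex Gaussian entries. The form is
\[
\ell(Y)=u^{\mathsf T}Yq_i+\theta\sum_{a,b}G_{ab}Y_{ab}.
\]
Given $i$, the value $\ell(Y)$ is a complex Gaussian of variance
\[
Q_i(Y)=|Yq_i|^2+\theta^2|Y|^2 .
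\]
Draw $N-1$ independent random forms. Almost surely their common kernel is a line, spanned by a matrix $Z$. Set
\[
\lambda_i=\frac1{\sqrt{Q_i(Z)}}
\qquad\text{and}\qquad
\sigma_i=\max_{w\in\R^D\setminus\{0\}}\frac{\lambda_i^2\ip w{q_i}^2}{\sum_l\lambda_l^2\bigl(\ip w{q_l}^2+\theta^2|w|^2\bigr)} .
\]
The noise only serves to handle degenerate inputs, and it is removed below.

\subsubsection{Analysis}

We compute the density of $Z$ as in the Kac--Rice formula; see \cite{EK,MR} for such calculations. We then compare it with the density obtained when $k$ of the forms are forced to use the index $i$. If $\sigma_i$ is large, then the second density is much larger than the first. This cannot happen often, since both integrate to one.

\begin{lemma}\label{lem:moment}
For every $i$ and every integer $1\le k<r$, we have
$\E\bigl[(n\sigma_i)^k\bigr]\le\binom{N-1}{k}\big/\binom{r-1}{k}\le\bigl(\frac{rD}{r-k}\bigr)^k$.
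\end{lemma}
\begin{proof}
Normalize $Z=(\zeta,1)$ with $\zeta\in\C^{N-1}$, and write the coefficients of a form as $(a,b)\in\C^{N-1}\times\C$. Consider any $N-1$ independent forms with densities $f_1,\dots,f_{N-1}$. For fixed $a_1,\dots,a_{N-1}$, the substitution $b_j=-a_j\cdot\zeta$ has real Jacobian $|\det(a_1,\dots,a_{N-1})|^2$. So the density of $\zeta$ is
\begin{equation}\label{eq:density}
\int|\det(a_1,\dots,a_{N-1})|^2\prod_jf_j(a_j,-a_j\cdot\zeta)\,da_j
=[t_1\cdots t_{N-1}]\,\det\Bigl(\sum_jt_jS_j\Bigr).
\end{equation}
Here the brackets extract a coefficient, and $S_j$ is the matrix of the Hermitian form $y\mapsto\int|a\cdot y|^2f_j(a,-a\cdot\zeta)\,da$. The equality holds because both sides are linear in each of the $N-1$ measures, and they agree for point masses.

Suppose that the $j$th form has the fixed index $i$. Then $f_j(a,-a\cdot\zeta)$ is the joint density of $(a,\ell(Z))$ at $(a,0)$. The density of $\ell(Z)$ at zero is $1/(\pi Q_i(Z))$, and the variance of $\ell(Y)$ given $\ell(Z)=0$ is $\min_{\tau\in\C}Q_i(Y+\tau Z)$. Hence $S_j=H_i/\pi$, where
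\[
H_i(Y)=\lambda_i^2\min_{\tau\in\C}Q_i(Y+\tau Z).
\]
We regard $H_i$ as a positive definite form on $\C^N/\C Z$, which is identified with the vectors $(y,0)$. For a uniform index we get $S_j=H/\pi$, where $H=\frac1n\sum_lH_l$.

By \eqref{eq:density}, the actual density of $\zeta$ is $\pi^{1-N}(N-1)!\det H$. If $k$ of the forms have index $i$ and the others are random, then the density is $\pi^{1-N}k!\,(N-1-k)!\,\det H\cdot e_k$, where $e_k$ is the $k$th elementary symmetric function of the eigenvalues of $H^{-1}H_i$. As the latter integrates to one,
\begin{equation}\label{eq:ek}
\E[e_k]=\binom{N-1}{k}.
\end{equation}

Let $w$ attain the maximum in $\sigma_i$, so that $\ip w{q_i}\neq0$. Consider the matrices $Y=vw^{\mathsf T}$, with $v\in\C^r$ orthogonal to $Zq_i$. For every $\tau$ we have $Q_i(Y+\tau Z)\ge|\ip w{q_i}v+\tau Zq_i|^2\ge\ip w{q_i}^2|v|^2$. Taking $\tau=0$ in each $H_l$ bounds $H$ from above, and we get
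\[
H_i(Y)\ge|v|^2\lambda_i^2\ip w{q_i}^2
\qquad\text{and}\qquad
H(Y)\le\frac{|v|^2}n\sum_l\lambda_l^2\bigl(\ip w{q_l}^2+\theta^2|w|^2\bigr).
\]
The first inequality shows that these matrices form a space of dimension at least $r-1$, even modulo $Z$. On this space $H_i\ge n\sigma_iH$. By the min-max principle, $r-1$ eigenvalues of $H^{-1}H_i$ are at least $n\sigma_i$. All the eigenvalues are positive, so $e_k\ge\binom{r-1}k(n\sigma_i)^k$. Now apply \eqref{eq:ek}.
\end{proof}

\subsubsection{Removing the noise}

Fix the random choices, and let $\theta$ tend to zero.

\begin{lemma}\label{lem:limit}
Almost surely, for small $\theta$ the kernel is spanned by a matrix $Z_0+\theta Z_1+O(\theta^2)$ with $Z_0\ne0$. The matrices $Z_0$ and $Z_1$ can be computed in $O(N^\omega)$ time.
\end{lemma}
\begin{proof}
The system is $(B+\theta W)Z=0$, where $W$ is Gaussian and independent of $B$. Apply row operations, depending only on $B$, that make the nonzero rows of $B$ independent. Divide the remaining equations by $\theta$. In the new system $(B'+\theta W')Z=0$, the matrix $B'$ consists of those independent rows, and of further rows that have a joint density given $B$. So $B'$ has rank $N-1$ almost surely.

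Append an equation that fixes to one a coordinate that is nonzero on $\ker B'$. The system is now nonsingular at $\theta=0$. Its solution is analytic in $\theta$, and the first two Taylor coefficients are found by solving two linear systems with the same matrix.
\end{proof}

The \emph{limit weights} of a list of vectors are defined as follows. If no vector $q$ of the list has $Z_0q=0$, then each vector gets the weight $1/|Z_0q|$. Otherwise, the vectors with $Z_0q=0$ get the weight $(|Z_1q|^2+|Z_0|^2)^{-1/2}$, and all others get zero. For the list $q_1,\dots,q_n$, these are the limits of $\lambda_i$ in the first case, and of $\theta\lambda_i$ in the second.

\begin{theorem}\label{thm:scale}
Let $q_1,\dots,q_n\in\R^D$ be nonzero, and let $\eps,\varphi\in(0,1)$. Set $k=\lceil3\eps^{-1}\ln(n/\varphi)\rceil$, $r=\lceil4/\eps\rceil k$ and $N=rD$. With probability at least $1-\varphi$, the limit weights are $(1+\eps)D/n$-balanced. The matrices $Z_0,Z_1$ are computed from $N-1$ random input vectors in $O(N^\omega)$ time, and then each weight takes $O(N)$ time.
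\end{theorem}
\begin{proof}
We have $r/(r-k)\le1+\eps/3$ and $(1+\eps/3)(1+\eps/2)\le1+\eps$. By Lemma~\ref{lem:moment} and Markov's inequality,
\[
\Pr[n\sigma_i>(1+\eps)D]\le(1+\eps/2)^{-k}\le\varphi/n .
\]
So for each $\theta$, all the $\sigma_i$ are at most $(1+\eps)D/n$ with probability at least $1-\varphi$. By Fatou's lemma, with probability at least $1-\varphi$ this holds for infinitely many $\theta\in\{1,1/2,1/3,\dots\}$.

The inequalities expressing this bound are homogeneous in $\lambda$. Normalize $\lambda$ so that it converges to the limit weights, and pass to the limit. The terms $\theta^2|w|^2$ vanish, and what remains is the definition of balanced weights.
\end{proof}

\subsection{Approximating a centerpoint}

\subsubsection{The algorithm}

We are given sampling access to a distribution $\Dist$ on $\R^d$, and parameters $\gamma,\varphi\in(0,1)$. Let $\eps=\gamma/7$ and $\varphi'=\varphi/4$. Let $n=\lceil(D/(\eps\varphi'))^c\rceil$ for a large constant $c$, and take $r$ and $N$ from Theorem~\ref{thm:scale} for $n,\eps,\varphi'$.
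\begin{enumerate}[label=(\roman*)]
\item Draw $N-1$ points from $\Dist$, and compute $Z_0,Z_1$ from their lifts.
\item Draw $m=\Theta(N)$ further points, and compute the limit weights of the list of their lifts.
\item Output the weighted average of these $m$ points.
\end{enumerate}

\subsubsection{Analysis}

\begin{theorem}\label{thm:fast}
Given a set of points in $\R^d$ (or sampling access to a distribution), and $\gamma,\varphi\in(0,1)$, one can compute a $\frac{1-\gamma}{2(d+1)}$-centerpoint with probability at least $1-\varphi$. The algorithm reads $O(N)$ random points and takes $O(N^\omega)$ time, where
\[
N=O\Bigl(\frac d{\gamma^2}\log\frac{2d}{\gamma\varphi}\Bigr).
\]
\end{theorem}
\begin{proof}
The running time follows from Theorem~\ref{thm:scale}. For the analysis only, draw $n$ independent points from $\Dist$, with lifts $q_1,\dots,q_n$, and let the algorithm sample from them. It picks distinct indices except with probability $(N+m)^2/n\le\varphi'$, and in that case it sees independent points from $\Dist$. So it suffices to analyze this version.

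Except with probability $2\varphi'$, two things hold. First, the $n$ points estimate the probability of every halfspace to within $\eps/D$ (Theorem~\ref{thm:sample}). Second, their limit weights $\lambda$ are $(1+\eps)D/n$-balanced.

Let $x_i=\lambda_iq_i$. Give the span of these vectors the inner product in which $\frac1n\sum_i\ip{x_i}v\,x_i=v$ for all $v$. Balance then says that $|x_i|^2\le(1+\eps)D\le2D$. Let $\bar x$ be the average of all the $x_i$, and let $\hat x$ be their average over the $m$ indices drawn in step (ii). Setting $g_i=\ip{x_i}{\hat x-\bar x}$, we have the identity
\[
\hat x=\frac1n\sum_i(1+g_i)\lambda_iq_i .
\]
For a random index $l$, the variable $\ip{x_i}{x_l}$ has second moment $|x_i|^2\le2D$, and absolute value at most $2D$. By Bernstein's inequality, if $m$ is a large enough multiple of $D\eps^{-2}\log(n/\varphi')$, then all the $|g_i|$ are at most $\eps$, except with probability $\varphi'$.

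In this event $\hat x\neq0$, so step (ii) draws a point with $\lambda_i>0$. It therefore uses the same case of the definition of limit weights as the full list does, and the output is the point represented by $\hat x$.

The weights $(1+g_i)\lambda_i$ are $\frac{(1+\eps)^3}{(1-\eps)^2}\frac Dn$-balanced. By Lemma~\ref{lem:depth}, the output has quality at least $(1-5\eps)/(2D)$ for the $n$ points. Its quality for $\Dist$ is therefore at least $(1-7\eps)/(2D)$.
\end{proof}

\begin{remark}
With Gaussian elimination, the running time is $\tO(d^3)$ for constant $\gamma$. Compared with \cite{HJ}, this is faster by a factor of about $d^4$, and the quality is better by a factor of about $d/2$.
\end{remark}

\section{Reaching the optimal quality via random linear programs}\label{sec:opt}

To gain the last factor of two, we look for $r$ subsets of the input whose convex hulls share a point, such that no input point is used too often. Such families are encoded by the tensor construction of Sarkaria \cite{Sa}. We pick one by solving a linear program with a random objective, and we lower the weight of any point that is overused.

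The objective is distributed, roughly, as a uniform point in a Minkowski sum of simplices. The relation between such sums and colorful choices is due to Adiprasito \emph{et al.} \cite{ABPPPS}. The idea of weighting configurations by the resulting volumes, and of rescaling the input to balance them, is taken from Hajiaghayi \cite{Ha}. As we allow the subsets to overlap, Pr\'ekopa's theorem is enough, and no mixed volumes need to be approximated.

\subsection{Setup}

We are given $n\ge d$ points, $\sigma$-balanced weights $\lambda^0$ for their lifts with $\sigma\le1/2$, and $\eps\in(0,1)$. Discard the points of weight zero, and keep writing $n$ for the number of remaining points. Use coordinates on the span of the remaining lifts $q_1,\dots,q_n$. Its dimension $D'$ is at most $\sigma n\le n/2$. For a large constant $c$, set
\[
r=\Bigl\lceil\frac c{(\eps\sigma)^2}\ln\frac n{\eps\sigma}\Bigr\rceil,\quad
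N=nr,\quad t=4r,\quad k=(1+\eps)\sigma r,\quad
\delta=\frac{\eps\sigma}8,\quad \xi=\frac\eps{2000\,r}.
\]
Let $E$ be the space of real $n\times r$ matrices with zero row sums. We denote a position in such a matrix by $e=(i,j)$. For positive weights $\lambda$, let
\[
L=\Bigl\{\bigl(\lambda_i\ip{w_j}{q_i}\bigr)_{ij}\;\Big|\;w_1,\dots,w_r\in\R^{D'},\ \textstyle\sum_jw_j=0\Bigr\}\subseteq E,
\]
and let $F$ be the orthogonal complement of $L$ in $E$. Then $\dim F=(r-1)(n-D')\ge N/4$. For $y\in F$, consider the dual pair of linear programs
\begin{equation}\label{eq:lp}
V(y)=\max_{\mu\in[0,1]^{n\times r},\ \mu\perp L}\ \sum_e\mu_e(y_e-t)
=\min_{z\in y+L}\ \sum_e(z_e-t)_+ .
\end{equation}
The \emph{load} of row $i$ in $\mu$ is the number of its nonzero entries.

\begin{lemma}\label{lem:cert}
Let $\mu\neq0$ be feasible for \eqref{eq:lp}, with all loads less than $k$. Then $x=\sum_i\lambda_i\mu_{ij}q_i$ does not depend on $j$, and it represents a point of depth greater than $r/k=1/((1+\eps)\sigma)$.
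\end{lemma}
\begin{proof}
The condition $\mu\perp L$ says exactly that the $r$ sums are equal. Some column of $\mu$ is nonzero, so $x\neq0$. A closed halfspace containing the represented point must contain a point from the support of each of the $r$ columns. Each point is in fewer than $k$ supports.
\end{proof}

Let $\I=\I(\lambda)=\int_Fe^{-V(y)}\,dy$, and let $\pi$ be the distribution on $F$ with density $e^{-V}/\I$. We will see that the optimal $\mu$ is unique for almost every $y$. We write $\load_i(y)$ for its loads.

\subsection{The algorithm}

We need two subroutines. The second finds an \emph{exact} solution, however ill-conditioned the input is, because the objective is random.

\begin{lemma}[Proof in Appendix~\ref{app:sampler}]\label{lem:sampler}
In $N^{4.38}r^{O(1)}$ expected time, one can draw a point of $F$ whose distribution is within total variation distance $\xi$ of $\pi$.
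\end{lemma}

\begin{lemma}[Proof in Appendix~\ref{app:solver}]\label{lem:solver}
There is a procedure that, given $y$, takes $N^{4.38}r^{O(1)}$ time, and returns either a feasible $\mu$ or a failure. It returns the optimal $\mu$ for all $y$ outside a set of $\pi$-measure at most $\xi$.
\end{lemma}

\paragraph*{The algorithm in detail.}
Start with $\lambda=\lambda^0$, and repeat the following iteration.
\begin{enumerate}[label=(\Alph*)]
\item Draw $y$ using Lemma~\ref{lem:sampler}, and compute $\mu$ using Lemma~\ref{lem:solver}. If this fails, or if $\mu=0$, go to the next iteration.
\item If all the loads are less than $k$, stop and output the point of Lemma~\ref{lem:cert}.
\item Otherwise, pick a row $i$ of load at least $k$, and divide $\lambda_i$ by $1+\delta$. We call this an \emph{update}.
\end{enumerate}

\subsection{Analysis}

For a row $i$, let $\I_i(s,a)$ be the value of $\I$ when the terms $(z_e-t)_+$ of that row in \eqref{eq:lp} are replaced by $a(z_e-s)_+$. We abbreviate $\I_i(s)=\I_i(s,1)$, so that $\I_i(t)=\I$. By Theorem~\ref{thm:prekopa}, $\log\I_i(s)$ is concave in $s$. The next lemma ties this function to the load.

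\begin{lemma}[Proof in Appendix~\ref{app:tiles}]\label{lem:tiles}
For almost every $y$, the optimal $\mu$ is unique. For all $s>0$ and $\tau\in(0,1]$,
\[
\I_i(\tau s)\ge\tau^{r-1}\I_i(s)
\qquad\text{and}\qquad
\I_i(\tau t)\ge\I\cdot\E_\pi\bigl[\tau^{\,r-1-\load_i}\bigr].
\]
\end{lemma}

\begin{lemma}\label{lem:size}
Let $z(y)$ denote a minimizer in \eqref{eq:lp}. For all positive weights $\lambda$:
\begin{enumerate}[label=(\roman*)]
\item $\I_i(s,a)\le2\,\I_i(s)$ for all $s\ge t$ and $a\in[1/2,1]$.
\item $\E_\pi|z(y)|^2=O(nr^4)$.
\item $|\log\I|=O(Nr\log N)$.
\item $\Pr_\pi[V(y)>0]\ge1/(45r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) It suffices to take $a=1/2$. With $g=\max_jz_{ij}$, we have
\[
e^{-\frac12\sum_j(z_{ij}-s)_+}\le e^{-\frac12(g-s)_+}
=\int_0^\infty\tfrac12e^{-x/2}\,\mathbf 1[g\le s+x]\,dx
\le\int_0^\infty\tfrac12e^{-x/2}e^{-\sum_j(z_{ij}-s-x)_+}\,dx .
\]
Multiply by the factors of the other rows, maximize over $z\in y+L$, and integrate over $y$. This gives $\I_i(s,1/2)\le\int_0^\infty\frac12e^{-x/2}\I_i(s+x)\,dx$. By Lemma~\ref{lem:tiles}, $\I_i(s+x)\le(1+x/s)^r\I_i(s)\le e^{x/4}\I_i(s)$, and the claim follows.

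(ii) Let $v_i=\sum_j(z_{ij}(y)-t)_+$. Halving the slope in row $i$ lowers $V(y)$ by at least $v_i/2$. So (i) gives $\E_\pi e^{v_i/2}\le2$. Row $i$ of $z(y)$ sums to zero, so its $\ell_1$-norm is at most $2(rt+v_i)$. Square, take expectations, and sum over $i$.

(iii) On the unit ball of $F$ we have $V=0$. Also, $y$ is the projection of $z(y)$ to $F$, so $V(y)\ge\|z(y)\|_1/2-Nt\ge|y|/2-Nt$. Integrate these two bounds.

(iv) Let $K=\{y\mid V(y)=0\}$, which is a convex body containing the origin, and let $x=1/(Nt)$. On $(1+x)K$ we have $V\le1$. The volume of $(1+x)K\setminus K$ is at least $x\dim F\cdot\mathrm{vol}(K)\ge\mathrm{vol}(K)/(16r)$. Hence $\Pr_\pi[V>0]\ge\Pr_\pi[V=0]/(44r)$.
\end{proof}

\paragraph*{The potential.}
Let $J(\lambda)=\det\bigl(\sum_i\lambda_i^2q_iq_i^{\mathsf T}\bigr)^{(r-1)/2}$ and $\Gamma=r\sigma\delta$. After $u$ updates, the potential is
\[
\Phi=\log\I(\lambda)+\log\frac{J(\lambda)}{J(\lambda^0)}+u\Gamma .
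\]
Call row $i$ \emph{heavy} if $\Pr_\pi[\load_i\ge k]\ge\xi/n$. Our choice of $r$ ensures that $\log(2n/\xi)\le\eps\Gamma/4$.

\begin{lemma}\label{lem:potential}
Initially $\Phi=O(Nr\log N)$, and at all times $\Phi\ge-O(Nr\log N)$. Any update increases $\Phi$ by at most $2\Gamma$. An update of a heavy row decreases $\Phi$ by at least $\eps\Gamma/2$.
\end{lemma}
\begin{proof}
By the Cauchy--Binet formula, $\log J$ is convex in the variables $\log\lambda_i$. Its partial derivatives are $r-1$ times the leverage scores, and at $\lambda^0$ these scores are at most $\sigma$. So $\log J(\lambda)\ge\log J(\lambda^0)-u\Gamma$, and $\Phi\ge\log\I(\lambda)$. The first two claims now follow from Lemma~\ref{lem:size}(iii).

Let $\lambda'$ result from an update of row $i$. Consider the map on $E$ that divides row $i$ by $1+\delta$. Its determinant is $(1+\delta)^{-(r-1)}$. It carries the old space $L$ onto the new one, multiplying volumes there by $J(\lambda')/J(\lambda)$. The induced map on $E/L\cong F$ has the ratio of these two numbers as its Jacobian. Moreover, $\bigl(\frac z{1+\delta}-t\bigr)_+=\frac1{1+\delta}(z-(1+\delta)t)_+$. Changing variables and using Lemma~\ref{lem:size}(i),
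\[
\frac{\I(\lambda')J(\lambda')}{\I(\lambda)J(\lambda)}
=\frac{\I_i\bigl((1+\delta)t,\frac1{1+\delta}\bigr)}{(1+\delta)^{r-1}\,\I}
\le\frac{2\,\I_i((1+\delta)t)}{(1+\delta)^{r-1}\,\I}.
\]
By Lemma~\ref{lem:tiles}, this is at most $2$. So $\Phi$ increases by at most $\log2+\Gamma\le2\Gamma$.

If the row is heavy, then log-concavity and Lemma~\ref{lem:tiles} give
\[
\frac{\I_i((1+\delta)t)}\I\le\frac\I{\I_i((1-\delta)t)}\le\frac n\xi\,(1-\delta)^{-(r-1-k)} .
\]
The change in $\Phi$ is then at most
\[
\log\frac{2n}\xi-(r-1)\log(1-\delta^2)+k\log(1-\delta)+\Gamma
\le\frac{\eps\Gamma}4+2r\delta^2-k\delta+\Gamma=-\frac{\eps\Gamma}2,
\]
since $2r\delta^2=\eps\Gamma/4$ and $k\delta=(1+\eps)\Gamma$.
\end{proof}

\begin{lemma}\label{lem:main}
Given $n\ge d$ points in $\R^d$, $\sigma$-balanced weights for their lifts with $\sigma\le1/2$, and $\eps\in(0,1)$, the algorithm outputs a point of depth greater than $1/((1+\eps)\sigma)$. Its expected running time is $n^{5.38}\bigl(\frac{\log n}{\eps\sigma}\bigr)^{O(1)}$.
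\end{lemma}
\begin{proof}
Any output is correct, by Lemma~\ref{lem:cert}. Call an iteration \emph{good} if it finds the optimal $\mu$, and all the rows of load at least $k$ are heavy. Given the past, an iteration is not good with probability at most $3\xi$: the sampler, the solver, and the rows that are not heavy each contribute $\xi$. By Lemma~\ref{lem:size}(iv), it is good and has $\mu\neq0$ with probability at least $1/(45r)-3\xi\ge1/(50r)$. In that case it either stops or updates a heavy row.

Subtract $\eps\Gamma/2$ from $\Phi$ when the algorithm stops. By Lemma~\ref{lem:potential}, the expected change of $\Phi$ in an iteration is at most
\[
-\frac{\eps\Gamma}{100r}+6\xi\Gamma\le-\frac{\eps\Gamma}{200r}\le-\frac1{200r}.
\]
As $\Phi$ can fall by only $O(Nr\log N)$ in total, the expected number of iterations is $O(Nr^2\log N)$. Each takes $N^{4.38}r^{O(1)}$ expected time.
\end{proof}

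\subsection{The result}

Leverage scores can be computed directly, so Theorem~\ref{thm:scale} can be repeated until it succeeds. Combining it with Lemma~\ref{lem:main}, we get the following. If $n\ge2(1+\eps)D$, then a point of depth greater than
\begin{equation}\label{eq:depth}
\frac n{(1+\eps)^2D}\ge(1-2\eps)\frac nD
\end{equation}
can be found in expected time $n^{5.38}\bigl(\frac{n\log n}{\eps D}\bigr)^{O(1)}$.

\begin{theorem}\label{thm:exact}
Given $n$ points in $\R^d$, a $\frac1{d+1}$-centerpoint can be computed in $(nd)^{O(1)}$ expected time. The output is always correct.
\end{theorem}
\begin{proof}
If $n\le D$, return an input point. If $D<n\le2D$, return a Radon point of $d+2$ input points, which has depth at least two. Otherwise, use \eqref{eq:depth} with $\eps=1/(3n)$. The depth is an integer greater than $(n-1)/D$, so it is at least $n/D$. The matrix $\mu$ certifies this.
\end{proof}

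For large point sets, we follow \cite{CEMST,DP,FD} in computing deep points of many small samples. Theorem~\ref{thm:fast} lets us combine only $\tO(d)$ of them.

\begin{theorem}\label{thm:opt}
Given a set of points in $\R^d$ (or sampling access to a distribution), and $\gamma,\varphi\in(0,1)$, one can compute a $\frac{1-\gamma}{d+1}$-centerpoint with probability at least $1-\varphi$, in $\tO\bigl(d^{6.38}\gamma^{-O(1)}\bigr)$ time.
\end{theorem}
\begin{proof}
Let $\eps=\gamma/3$ and $n=\lceil2\eps^{-2}D\ln(20D)\rceil$. Define a distribution $\Dist'$ by the following experiment. Draw $n$ random input points, and compute a point whose depth among them is as in \eqref{eq:depth}. Cut the computation at twice its expected time bound, and make up to $\lceil\log_2(20D)\rceil$ attempts. If all of them fail, return an arbitrary point. One draw from $\Dist'$ takes $\tO(d^{5.38}\gamma^{-O(1)})$ time.

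Fix a closed halfspace $h$ whose probability under the input is less than $(1-3\eps)/D$. A draw from $\Dist'$ lies in $h$ only if all the attempts fail, or $h$ contains at least $(1-2\eps)n/D$ of the $n$ points. By Bernstein's inequality, the latter has probability at most $e^{-\eps^2n/(2D)}\le1/(20D)$. So $h$ has probability at most $1/(10D)$ under $\Dist'$.

Use Theorem~\ref{thm:fast}, with $\omega=2.38$, to compute a $1/(4D)$-centerpoint of $\Dist'$ from $\tO(d)$ draws. Such a point lies in none of the halfspaces $h$ above. It is therefore a $(1-\gamma)/D$-centerpoint of the input.
\end{proof}

\begin{remark}
For constant $\gamma$, this is essentially the running time of \cite{HJ} with fast matrix multiplication, while the quality rises from about $1/d^2$ to within $1-\gamma$ of the optimum. The hidden polylogarithmic factors are large. Theorem~\ref{thm:fast} is by far the simpler and faster algorithm.
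\end{remark}

\section{Application: Lower bounding a convex function}\label{sec:app}

Har-Peled and Jones \cite{HJ} solve the following problem with $O(d^2\log n)$ queries. Running their method with Theorem~\ref{thm:fast} saves a factor of $d$.

\begin{corollary}
Let $P$ be a set of $n\ge2$ points in $\R^d$, and let $f:\R^d\to\R$ be convex, with an oracle for its values and subgradients. A point $c$ with $f(c)\le\min_{p\in P}f(p)$ can be found with $O(d\log n)$ queries in expectation.
\end{corollary}
\begin{proof}
In each round, apply Theorem~\ref{thm:fast} with $\gamma=\varphi=1/2$ to the remaining points, and query a subgradient $v$ at the resulting point $c$. Discard all $p$ with $\ip v{p-c}\ge0$; these satisfy $f(p)\ge f(c)$. With probability at least $1/2$, a round discards at least a $1/(4D)$ fraction of the points. When none remain, return the best point queried.
\end{proof}

\appendix
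\section{Missing proofs from Section~\ref{sec:opt}}\label{app}

Let $A$ be a matrix whose rows form an orthonormal basis of $L$. It has $N$ columns, indexed by positions, and $\mu\perp L$ means $A\mu=0$. A \emph{basis} is a set $T$ of positions such that the submatrix $A_T$ is square and invertible. Since $L\subseteq E$, the columns indexed by one row sum to zero. So no basis contains a whole row.

\subsection{Proof of Lemma~\ref{lem:tiles}}\label{app:tiles}

We allow each row to have its own positive threshold, and write $t_e$ for the threshold at position $e$.

\paragraph*{Patterns.}
To break ties, replace the constraint $A\mu=0$ by $A\mu=A\beta$, for a generic positive $\beta$ close to zero. A \emph{pattern} is a partition $(T,T^+,T^-)$ of the positions, with $T$ a basis, that has the following property: the solution of $A\mu=A\beta$ with $\mu=1$ on $T^+$ and $\mu=0$ on $T^-$ lies in $[0,1]^N$.

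By genericity, this solution has $0<\mu_e<1$ on $T$. As $\beta$ is small, the corresponding solution of $A\mu=0$ also lies in $[0,1]^N$. The set of patterns does not depend on the thresholds.

\paragraph*{Tiles.}
For a basis $T$ and $y\in F$, exactly one $z\in y+L$ has $z_e=t_e$ on $T$. The map $y\mapsto z$ is an affine bijection onto $\{z\in E\mid z_e=t_e\text{ on }T\}$, and its linear part does not depend on the thresholds. For $e\notin T$, the function $z_e-t_e$ of $y$ is not identically zero. Indeed, it is nonconstant if the row of $e$ has another position outside $T$, and it is negative otherwise.

The \emph{tile} of a pattern is the set of $y$ with $z_e>t_e$ on $T^+$ and $z_e<t_e$ on $T^-$. The perturbed program has an optimal basis for every $y$, so almost every $y$ lies in a tile. On a tile, complementary slackness shows that the solution of the pattern is the unique optimum, for both the perturbed and the original program. The perturbed solution determines the pattern, so the tiles are disjoint. On a tile we also have $V(y)=\sum_{e\in T^+}(z_e-t_e)$.

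\paragraph*{Integrating over a tile.}
Consider a nonempty tile, and let row $i$ have threshold $s$. Describe this row by the excesses $v_e=z_e-s>0$ on $T^+$, and the slacks $s-z_e>0$ on $T^-$. The only constraint is that the row sums to zero, which means that the slacks add up to $rs+\|v\|_1$. Let their number be $h+1\ge1$. The integral of $e^{-V}$ over the tile is then a constant, independent of $s$, times
\[
f(s)=\int_{v>0}e^{-\|v\|_1}\bigl(rs+\|v\|_1\bigr)^h\,dv .
\]
For $\tau\le1$ we have $f(\tau s)\ge\tau^hf(s)$. Since $\mu$ vanishes on $T^-$, we have $h\le r-1-\load_i\le r-1$ on the tile. Summing over the patterns gives both inequalities. \qed

\subsection{Proof of Lemma~\ref{lem:sampler}}\label{app:sampler}

We use the subgradient Langevin algorithm, and adapt its analysis by Durmus \emph{et al.} \cite{DMM} to approximate subgradients. Let $W$ be the quadratic Wasserstein distance, and let $\mathcal H(\rho)=\int\rho\log\rho$. We use the following inequality \cite[Lemma 5]{DMM}. Let $\rho'$ and $\pi$ have finite second moments, with $\mathcal H(\pi)<\infty$. If $\rho$ is the convolution of $\rho'$ with a centered Gaussian of covariance $2h\cdot\mathrm{Id}$, then
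\begin{equation}\label{eq:heat}
2h\bigl(\mathcal H(\rho)-\mathcal H(\pi)\bigr)\le W^2(\rho',\pi)-W^2(\rho,\pi).
\end{equation}

Start at $y_0'=0$. For $s=1,\dots,S$, obtain $y_s$ by adding to $y'_{s-1}$ a Gaussian in $F$ of covariance $2h\cdot\mathrm{Id}$. Use Theorem~\ref{thm:lp} to find $x\in[0,1]^N$ with $|Ax|\le\eta$ and $\sum_ex_e(y_{s,e}-t)\ge V(y_s)-\eta$. Set $y_s'=y_s-hg$, where $g$ is the projection of $x$ to $F$. At the end, output $y_s$ for a uniformly random $s$.

Let $\rho_s$ and $\rho_s'$ be the laws of $y_s$ and $y_s'$. Couple $y_s$ optimally with $y^*\sim\pi$, and let $z^*=z(y^*)$. The vector $z^*-y^*$ is the projection of $z^*$ to $L$, so
\[
V(y^*)\ge\sum_ex_e(z_e^*-t)\ge\sum_ex_e(y^*_e-t)-\eta|z^*|
\ge V(y_s)+\ip g{y^*-y_s}-\eta(1+|z^*|).
\]
Expanding $|y_s-hg-y^*|^2$, and using $|g|^2\le N$, we get
\[
2h\bigl(\E_{\rho_s}V-\E_\pi V\bigr)\le W^2(\rho_s,\pi)-W^2(\rho_s',\pi)+h^2N+2h\eta(1+\E|z^*|).
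\]
Add \eqref{eq:heat} for the step from $\rho'_{s-1}$ to $\rho_s$. The left side becomes $2h\,\mathrm{KL}(\rho_s\|\pi)$, and the distances telescope. By convexity of the divergence, the law $\bar\rho$ of the output satisfies
\[
\mathrm{KL}(\bar\rho\|\pi)\le\frac{\E|y^*|^2}{2hS}+\frac{hN}2+\eta(1+\E|z^*|).
\]
By Lemma~\ref{lem:size}(ii), $\E|y^*|^2\le\E|z^*|^2=O(Nr^3)$. Take $h=\xi^2/N$, $S=O(N^2r^3/\xi^4)$ and $\eta=N^{-O(1)}$, so that the divergence is at most $2\xi^2$. Pinsker's inequality then bounds the total variation distance by $\xi$.

Finally, $1/\xi=O(r^2)$, $\log N=O(r)$ and $\E|y_s|=N^{O(1)}$. So each of the $N^2r^{O(1)}$ steps takes $O(N^{2.38}\log N)$ expected time. \qed

\subsection{Proof of Lemma~\ref{lem:solver}}\label{app:solver}

\paragraph*{Most objectives are well conditioned.}
By Lemma~\ref{lem:size}(ii), we have $|y|\le R_0=N^{O(1)}$ except with probability $\xi/2$. The boundaries of the tiles lie in at most $N2^N$ hyperplanes, one for each basis and position. The points of norm at most $R_0$ that are within distance $\zeta$ of one of them have volume at most $N2^N\cdot2\zeta(2R_0)^N$. The density of $\pi$ is at most $1/\I$. By Lemma~\ref{lem:size}(iii), these points have probability at most $\xi/2$ for some $\zeta=e^{-O(Nr\log N)}$.

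So assume that $|y|\le R_0$, and that the closed ball of radius $\zeta$ around $y$ lies in the tile of a pattern $(T,T^+,T^-)$. Write $z=y+A^{\mathsf T}w$ for the corresponding minimizer. We have the following bounds.
\begin{enumerate}[label=(\alph*)]
\item Throughout the ball, $|w|\le|z|\le2(V+Nt)\le R_1=N^{O(1)}$.
\item For $e\notin T$, we have $|z_e-t|\ge\zeta/\sqrt2$. Indeed, if its row has another position $e'\notin T$, then moving an amount $x$ from $z_e$ to $z_{e'}$ moves $y$ by at most $\sqrt2|x|$. Otherwise $z_e=-(r-1)t$.
\item $\|A_T^{-1}\|\le r+2rR_1/\zeta$. Indeed, a unit vector $v\in\R^T$ extends to some $\bar v\in E$ with $|\bar v|\le r$. Moving $y$ by $\zeta/r$ times the projection of $\bar v$ to $F$ stays in the ball. This changes $z$ by $(\zeta/r)(\bar v-A^{\mathsf T}A_T^{-\mathsf T}v)$, which has norm at most $2R_1$ by (a).
\end{enumerate}
Fix $R=e^{O(Nr\log N)}$ that bounds $|w|$, $\|A_T^{-1}\|$, the norm of the objective, and $1/|z_e-t|$ for all $e\notin T$. We use Theorem~\ref{thm:lp} with $\eta=1/(8NR^2)$. In the spirit of Tardos \cite{Ta}, approximate solutions will reveal the basis one position at a time.

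\paragraph*{The first round.}
Let $\mu$ be the optimum of \eqref{eq:lp}, and let $x\in[0,1]^N$ be an approximate optimum. Then
\[
\eta\ge\sum_e(\mu_e-x_e)(y_e-t)=\sum_{e\notin T}|z_e-t|\,|\mu_e-x_e|+\ip{Ax}w .
\]
So $|\mu_e-x_e|\le2R^2\eta<1/2$ outside $T$. Rounding $x$ gives a vector $\mu^0\in\{0,1\}^N$ that agrees with $\mu$ outside $T$.

Let $s_e=1-2\mu^0_e$, and let $\bar A$ be $A$ with column $e$ multiplied by $s_e$. The vector $\nu$ with $\nu_e=s_e(\mu_e-\mu_e^0)$ is nonnegative and supported on $T$. It satisfies $\bar A\nu=b$, for the known vector $b=-A\mu^0$. The known costs $c_e=s_e(t-y_e)$ can be written as $c=g+\bar A^{\mathsf T}w$, where $g_e=|z_e-t|$. It remains to find $\nu$.

\paragraph*{The later rounds.}
Maintain a set $U\subseteq T$, initially empty. Let $b'$ be the component of $b$ orthogonal to the columns of $\bar A_U$. If $b'=0$, then $\nu$ is supported on $U$, and we find it by solving a linear system.

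Otherwise, scale $b'$ to unit length. Then $b'=\bar A\nu'$ for some $\nu'$ supported on $T$, which is nonnegative outside $U$ and has $|\nu'|\le R$. Approximately minimize $\ip cx$ subject to $\bar Ax=b'$, with $x_e\in[-R,R]$ on $U$ and $x_e\in[0,R]$ elsewhere. Since $\nu'$ is feasible and $\ip g{\nu'}=0$,
\[
\eta\ge\ip c{x-\nu'}=\ip gx+\ip w{\bar Ax-b'} .
\]
Hence $x_e\le2R^2\eta=1/(4N)$ for all $e\notin T$. On the other hand, $b'$ is orthogonal to the columns in $U$, and all the columns have norm at most one. So
\[
\tfrac12\le\ip{b'}{\bar Ax}\le\sum_{e\notin U}x_e .
\]
The position $e\notin U$ with the largest $x_e$ has $x_e\ge1/(2N)$, and therefore belongs to $T$. Add it to $U$.

There are at most $N+1$ rounds, each taking $O(N^{2.38}\log R)$ time, for a total of $N^{4.38}r^{O(1)}$. For an arbitrary $y$, we stop the procedure at this time bound, and report a failure unless it has produced a feasible $\mu$. \qed

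\end{document}
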